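\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}{\bar\jmath}
\newcommand{\En}{\mathsf{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\con}{con}

\begin{document}

\title[Polymer collapse on the cubic lattice]{Collapse of the interacting self-avoiding walk on the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nearest neighbor self-avoiding walk on $\Z^3$ with a reward $\beta$ for each self-contact. For large $\beta$ we prove that the free energy $f$ exists, that the partition function is $\exp(nf-\Theta(\beta n^{2/3}))$, and that the walk condenses on the length scale $n^{1/3}$. This confirms the surface exponent predicted by Owczarek, Prellberg and Brak. For small $\beta$ the surface term is absent, so the model has a collapse transition. The proof uses the Gibbs variational principle and the equivalence of ensembles to carry information from shift-invariant measures on infinite paths over to one walk of fixed length.
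\end{abstract}

\maketitle

\section{Introduction}

This article deals with the interacting self-avoiding walk on the simple cubic lattice, Orr's model \cite{orr} of a polymer in a poor solvent. A self-avoiding walk with $n$ monomers receives a factor $e^\beta$ for each \emph{contact}, that is, each pair of monomers that are lattice neighbors without being consecutive. For large $\beta$ the walk is expected to \emph{collapse} to a droplet of radius of order $n^{1/3}$. Owczarek, Prellberg and Brak \cite{opb} conjectured that the surface of this droplet shows in the partition function $Z_n(\beta)$ as a factor $\exp(-\mathrm{const}\cdot n^{2/3})$.

Little has been proved. Tesi, Janse van Rensburg, Orlandini and Whittington \cite{tesi} showed that the free energy of polygons exists, and that it equals that of walks when $\beta\le0$. Ueltschi \cite{ueltschi} and Hammond and Helmuth \cite{hh} treated variants of the model with weak attraction. Collapse is known for two planar models with restricted paths: the partially directed walk, whose surface term was computed by Legrand and P\'etr\'elis \cite{lp}, and the prudent walk \cite{pt}. Berestycki and Yadin \cite{by} proved condensation for a walk without self-avoidance. For the self-avoiding walk, the existence of a transition is recorded as open in \cite{pt,cnpt}, and so is the existence of the free energy at large $\beta$ \cite{cnpt,bgj}.

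The two planar models have no entropy in the collapsed phase. Ours has, and next to nothing is known about the resulting liquid of nearly Hamiltonian paths. We prove collapse without analyzing this liquid. The main result is Theorem \ref{thm:can}. In short, for large $\beta$:
\begin{itemize}
\item $Z_n(\beta)=\exp(nf-\Theta(\beta n^{2/3}))$ for a suitable $f=f(\beta)$.
\item With high probability, all but a small fraction of the monomers lie in a bounded number of cubes of side $n^{1/3}$.
\end{itemize}
The first statement fails for small $\beta>0$ (Proposition \ref{prop:weak}).

The guiding idea comes from Jansen's work on continuum percolation \cite{jansen}. There the variational principle and the equivalence of ensembles let grand-canonical, infinite volume measures, controlled by filling empty regions as in \cite{py}, speak about clusters at fixed particle number. Our cluster is the polymer. We fill its holes with a sample from a dense shift-invariant equilibrium measure. The variational principle says that such a sample has the right free energy in a region of any shape. It follows that a high density cannot decrease gradually as the chemical potential is lowered (compare the forbidden gap argument of \cite{bk}). At the threshold we then fill the space \emph{around} the walk. Holes of supercritical self-avoiding walks were filled by other means in \cite{dky}.

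The main obstacle is that $\Z^3$ is bipartite. As for dimers \cite{csw}, the paths carry a conserved flux. The flux of the filling need not match that of the polymer, and a hole whose boundary sites all have one color cannot be filled with any gain of energy. We show that one of two surgeries always pays: filling up to the boundary of the hole, or replacing in addition a layer of polymer with thickness of order $\beta$.

Some things are not proved here. Our transition concerns the surface free energy. We do not show that $f$ is non-analytic or that there is only one transition point. Nor do we exclude thin tentacles: our bound on the diameter is only $O(n^{2/3})$.

Sections \ref{sec:setting} and \ref{sec:results} contain the setting and the results. Sections \ref{sec:surgery} and \ref{sec:entropy} provide combinatorial and entropic tools. Section \ref{sec:peierls} proves the central estimate, from which Section \ref{sec:proofs} deduces the theorems. Weak attraction is treated in Appendix \ref{app:weak}.

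\section{Setting}\label{sec:setting}

\subsection{Geometry}
Distances are taken in the maximum norm. For $A\subset\Z^3$, $A^t$ is the set of sites within distance $t$ of $A$, and $\partial A$ is the set of edges with exactly one endpoint in $A$. Put $\Lambda_L=\{1,\dots,L\}^3$. Cubes of a grid are \emph{$*$-adjacent} if they touch. The letters $c,C$ denote positive absolute constants. We use two standard facts.
\begin{itemize}
\item[(I)] If $A$ is a subset of a cube $Q$ of side $a$, and $v=\min(|A|,|Q\setminus A|)$, then at least $cv^{2/3}\ge cv/a$ edges of $\partial A$ lie in $Q$.
\item[(T)] If $A$ is $*$-connected and finite or cofinite, and $B$ is a connected component of its complement, then the sites of $B$ that are $*$-adjacent to $A$ form a connected set \cite{timar}.
\end{itemize}

\subsection{Walks and polygons}
We identify self-avoiding walks and polygons with their edge sets, and write $V=V(\omega)$ for the occupied sites. Let $\con(\omega)$ be the number of contacts and $Z_n(\beta)=\sum e^{\beta\con(\omega)}$, the sum being over walks from the origin with $|V|=n$. The terms of this sum define the polymer measure. Set
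\[
J=\beta/2,\qquad w(\omega)=\exp(\mu|V|-J|\partial V|),
\]
where $\mu$ is a chemical potential. Since $\con(\omega)=2n+1-|\partial V|/2$,
\begin{equation}\label{eq:Zw}
Z_n(\beta)\,e^{-(2\beta-\mu)n}=e^\beta\sum_{|V(\omega)|=n}w(\omega).
\end{equation}
Let $\Xi_L(\mu)$ be the total weight of the polygons in $\Lambda_L$, the empty one included.

\subsection{Pressure and equilibrium measures}
A \emph{pattern} $\xi$ on $A$ is a set of edges touching $A$ in which each site of $A$ has degree $0$ or $2$. A site thus has $16$ possible states. The pattern is \emph{full} if all these degrees are $2$, and \emph{acyclic} if it has no cycle within $A$. Its energy $\En(\xi)$ is the number of lattice edges within $A$ that join an occupied to a vacant site, and $w(\xi)=e^{\mu|V|-J\En(\xi)}$. To \emph{glue} patterns on disjoint sets, we keep an edge leaving one of the sets only if two patterns contain it.

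Let $Z(A)$ be the total weight of the acyclic patterns on $A$, and $\mathcal N_L$ the number of full acyclic patterns on $\Lambda_L$. By submultiplicativity the limits
\[
p(\mu)=\lim L^{-3}\log Z(\Lambda_L),\qquad \kappa=\lim L^{-3}\log\mathcal N_L
\]
exist and are infima. The pressure $p$ is convex, and $p\ge\max(0,\kappa+\mu)$.

Let $\Omega$ be the compact space of acyclic patterns on $\Z^3$. A shift-invariant probability measure $P$ on $\Omega$ has an entropy $s(P)$, an energy $\mathsf e(P)$ and a density $\rho(P)$ per site. The variational principle states that
\begin{equation}\label{eq:var}
p(\mu)=\max_P\bigl(s(P)-J\mathsf e(P)+\mu\rho(P)\bigr).
\end{equation}
(As in \cite{mis}, a maximizer is obtained as a limit of the shift averages of the measures defined by $Z(\Lambda_L)$.) Maximizers are called \emph{equilibrium measures}. Taking limits as $\mu'\downarrow\mu$ and averaging, we find one that has density $p'(\mu+)$ and is invariant under permutations of the coordinates. If $\eta$ is a sample of an equilibrium measure and $A$ is finite, the Shannon entropy of the restriction $\eta_A$ is at least $s(P)|A|$. Hence
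\begin{equation}\label{eq:anyshape}
\Ent(\eta_A)+\E\log w(\eta_A)\ge p|A|.
\end{equation}

\subsection{Flux}
Let $\chi(y)=(-1)^{y_1+y_2+y_3}$, and call $y$ \emph{black} if $\chi(y)=1$. The \emph{flux} of an edge set $\omega$ from $y$ to $y+e_i$ is
\[
j_{\omega,i}(y)=\chi(y)\mathbf 1\bigl(\{y,y+e_i\}\in\omega\bigr).
\]
With $\dv u(y)=\sum_i(u_i(y)-u_i(y-e_i))$ we have $\dv j_\omega=\chi\deg_\omega$. We also write $\nabla_i\varphi(y)=\varphi(y+e_i)-\varphi(y)$.

Given an even integer $K$, let $\bar g(z)$ be the average of $g$ over the \emph{$K$-cube} $z+[0,K)^3$. A field $u:\Z^3\to\R^3$ is \emph{admissible} if
\begin{equation}\label{eq:adm}
|u|_\infty\le\tfrac12+C/K,\qquad |u|_1\le1+C/K,\qquad|\nabla u|\le C/K .
\end{equation}
If all degrees of $\omega$ are at most two, counting edges shows that $\jb_\omega$ is admissible.

\section{Results}\label{sec:results}

\subsection{Grand-canonical ensemble}
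Let $\mu_c=\sup\{\mu:p(\mu)=0\}$. By Lemma \ref{lem:pressure} below, $p$ is also the growth rate of $\Xi_L$. In particular $-\log5\le\mu_c\le0$. At low temperature the density jumps at $\mu_c$ from zero to almost one.

\begin{theorem}\label{thm:gc}
For every $\delta>0$ and all sufficiently large $\beta$, $p'(\mu_c+)\ge1-\delta$.
\end{theorem}

\subsection{Walks of fixed length}

\begin{theorem}\label{thm:can}
There are $\beta_0,c,C>0$ such that the following holds for $\beta\ge\beta_0$ and $n\ge n_0(\beta)$, with $f=2\beta-\mu_c$.
\begin{enumerate}
\item $\exp(nf-C\beta n^{2/3})\le Z_n(\beta)\le\exp(nf-c\beta n^{2/3})$.
\item With probability at least $1-\exp(-\beta n^{2/3})$, for every $\gamma\in[n^{-1/4},1]$, all but $\gamma n$ monomers can be covered by $C\gamma^{-3}$ cubes of side $\gamma n^{1/3}$.
\end{enumerate}
\end{theorem}

For general $\beta$ put $f=\limsup n^{-1}\log Z_n(\beta)$.

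\begin{prop}\label{prop:weak}
There is $\beta_1>0$ such that $\sum_nZ_n(\beta)e^{-nf}=\infty$ for $\beta\le\beta_1$.
\end{prop}

Thus the surface free energy $\liminf n^{-2/3}(nf-\log Z_n)$ is at most $0$ for $\beta\le\beta_1$ and at least $c\beta$ for $\beta\ge\beta_0$.

\section{Surgery}\label{sec:surgery}

All edge sets in this section have degrees at most two. A \emph{switch} of $\omega$ is a pair of opposite sides of a unit square that both belong to $\omega$. \emph{Flipping} it means replacing it by the other two sides. Given a family of disjoint switches and a set $S$ of sites, we say that $\omega$ is \emph{tied} by $S$ if $\omega$, the squares of the switches and the lattice graph on $S$ together form a connected graph.

\begin{lemma}\label{lem:repair}
Let a finite edge set $\omega$ be tied by a finite set $S$. Suppose that all sites of degree one lie in $S$, an even number in each connected component of $S$. Then $\omega$ can be turned into a single polygon by flipping switches and changing edges in $S^C$.
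\end{lemma}

\begin{proof}
If we contract each component of $S$, all degrees become even, so no edge is a bridge. Flipping a switch between two components of this graph therefore merges them. So we may assume that $\omega$ is tied without switches.

\emph{Contracting an octahedron.} Let $\Sigma_n=\{|x|_1=n\}$ with $n\ge7$, and erase all edges within $\{|x|_1\le n\}$. Call the sites of degree one in $\Sigma_n$ \emph{ends}. Two ends are \emph{partners} if they belong to the same path. We claim that all ends can be joined to $\Sigma_{n-1}$ without closing a cycle.

A \emph{chain} is a sequence $x_1,\dots,x_a\in\Sigma_n$ with $a\ge3$, together with sites $y_1,\dots,y_{a-1}\in\Sigma_{n-1}$ such that $y_i$ is adjacent to $x_i$ and $x_{i+1}$. If some $x_i$ is not an end, move all ends of the chain towards it, each to its own site $y$. Otherwise $x_2$ is not the partner of both $x_1$ and $x_3$. Join it to one that is not, and move the other ends towards this pair.

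The six tips of $\Sigma_n$ go to the tips of $\Sigma_{n-1}$, so it suffices to partition the other sites into chains with disjoint sets of $y$'s. Each of the twelve open edges of the octahedron is a chain. Each open face is a triangle $\{(a_1,a_2,a_3):a_i\ge0,\ \sum a_i=n-3\}$. Its rows $a_3=\mathrm{const}$ with at least six sites are chains. What remains is a copy of the triangle with sum $4$, which splits into
\[
(004,103,202),\ (013,022,031),\ (040,130,121),\ (400,310,220),\ (301,211,112).
\]
In all cases $y_i$ is the coordinatewise minimum of $x_i$ and $x_{i+1}$, and these sites are distinct. The claim follows. By iteration, all ends can be brought to $\Sigma_6$.

If $n$ is a large constant, we can do this while leaving a cube of side $300$ vacant. In one face, split each of the first $n/10$ rows at $a_1=n/5$ into two chains, and contract these separately for $n/10$ steps. The gap between them grows by one site per step and is never visited again.

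\emph{A local operation.} Let $A$ be a finite connected set. Run through $A$ by nearest neighbor steps, and at each site erase and contract the octahedron of radius $7$ centered there. Each octahedron contains the ends left by the preceding one. At the last site use a large octahedron to create a vacant cube. With further small octahedra, carry the ends around the cube and then along an axis to its center $z$.

Now erase the octahedron of radius $100$ around $z$. All ends lie within $\ell^1$-distance $7$ of the axis, near one tip, so there are at most $113$ of them. Extend them parallel to the axis into a common $15\times15$ square, and order them along a Hamiltonian path of this square. If there are at least three, two consecutive ones are not partners. Join these along the path, advance the others by one layer, and repeat. Join the last two ends by a path through $z$.

This operation acts within a constant distance $R_0$ of $A$. It removes the sites of degree one from $A$, provided that their number is even and that there are no others in $A^{R_0}$. If there are none at all, it replaces all cycles that lose an edge, among them all cycles that meet $A$, by a single cycle.

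\emph{Conclusion.} Cover $S$ by cubes from a grid of side $10R_0$, and let $A_1,A_2,\dots$ be the components of the $1$-neighborhood of their union. Apply the operation to each $A_i$. All degrees are now even. Then apply it to each $A_i^{R_0}$. Since $\omega$ was tied, a single cycle remains.
\end{proof}

A vacancy absorbs two units of flux and costs six boundary edges. The next two lemmas show that this rate of three edges per unit of flux can be attained.

\begin{lemma}\label{lem:seam}
There is an integer $C_0$ with the following property. Let $k$ and $\lambda\in[C_0k,2C_0k]$ be even. Prescribe the edges that enter a $k\times k\times\lambda$ box through its bottom and top, and let $q,q'$ be their upward fluxes. Then there are an edge set in the box, disjoint switches and a connected set $S$ of at most $Ck$ sites, containing the edges of the box, such that the following holds. After gluing, all sites of degree one lie in $S$, the edge set is tied by $S$, and at most $|q-q'|/2+Ck$ sites of the box are vacant.
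\end{lemma}

We call such a box a \emph{seam}.

\begin{proof}
Consider first a planar sheet with $k$ columns. The vertical edges at a given height form a word in $\{0,1\}^k$. After changing the first two letters and the last one, we may assume that the bottom and top words begin and end with $1$, and that their fluxes differ by an even number. We build layers of height two from the tiles
\[
1\to1,\quad 10\to10,\quad 01\to01,\quad 110\to011,\quad 00\to11,\quad 010\to111 .
\]
In the second and third tile the strand makes a detour through the empty column. In the fourth, both strands move one step to the right. The fifth is a U-turn that opens upwards. In the last, the strand moves to the left, a U-turn occupies the two upper sites on the right, and one site is vacant. The other tiles have no vacancy.

Starting from the bottom word, use $00\to11$ to isolate all zeros. Then let the zeros travel to the left by $110\to011$, never touching the first column. They start one after the other, from left to right, at intervals of three layers. Two zeros that become adjacent are removed by $00\to11$, and zeros at rest use $10\to10$. After $Ck$ layers the zeros occupy every second column of an interval that starts in column $2$ or $3$. Their number is the absolute value of the flux, and the starting column is determined by its sign. Proceed in the same way downwards from the top.

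Next apply $010\to111$ to rightmost pairs of zeros, until the two words agree outside columns $2$ and $3$. The number of vacancies is at most half the difference of the fluxes. Every strand built so far reaches the middle of the sheet. There we insert one layer for each pair of consecutive strands. In it the right strand of the pair goes straight, the zeros to its left use $10\to10$, and those to its right use $01\to01$. This creates a switch between the two strands. Pad both halves to a fixed height and glue them. Sites of degree one occur only near the corners of the two halves.

In three dimensions, give each column the value $1$ if its edge is present with black lower endpoint, or absent with white lower endpoint, and the value $0$ otherwise. The flux is the sum of these values minus $k^2/2$. Use sheets parallel to $e_1$ to rearrange the bottom values within each row. Place the ones cyclically, each row starting where the preceding row stopped. Then the sums in direction $e_2$ differ by at most one. Do the same at the top, and connect the two results by sheets parallel to $e_2$. Let $S$ be a bounded neighborhood of the edges of the six boxes formed by the half-sheets.
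\end{proof}

Let $N$ be a large integer. Let $m$ be the square of a multiple of $2N$, and large in terms of $N$. Set
\begin{equation}\label{eq:scales}
K=Nm,\qquad k=NK,\qquad\lambda=C_0k,\qquad h=N^2\lambda .
\end{equation}
From now on, \emph{tiles} are the cubes of a grid of side $h$. Their faces are divided into $k\times k$ \emph{windows}.

\begin{lemma}\label{lem:flow}
Let $u$ be admissible, let $T$ be a $*$-connected union of $a$ tiles, and let $\xi$ be a pattern on its complement. There are an edge set in $T$, disjoint switches and a connected set $S\subset T^C$ with $|S|\le Cah^2/N$ such that the following holds. After gluing, all sites of degree one lie in $S$, and the part of the configuration that touches $T$ is tied by $S$. The number of boundary edges that touch $T$ is at most
\[
3\sum_T|\dv u|+3\sum_{\text{windows of }\partial T}|\text{flux of }j_\xi-u|+v+Cah^2/N,
\]
where $v$ is the number of edges of $\partial T$ whose outer endpoint is vacant.
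\end{lemma}

\begin{proof}
\emph{An integer flow.} In each tile take the concentric \emph{block} of side $h-2\lambda$ and divide it into cubes of side $m$. Divide the tile into equally many boxes, by using in each coordinate intervals of length $m$, except that the first and the last $N\lambda/m$ have length $m+m/N$. To each face of an $m$-cube assign the flux of $u$ through the corresponding face of the corresponding box, multiplied by $(1-C/N)\,2/m^2$. By \eqref{eq:adm}, for a suitable $C$ this flow is at most $1$ through each face. The total inflow and the total outflow of a cube are at most $2$, and they differ by less than $1$.

Make the flow a circulation as follows. Represent each cube by an arc. Attach all sources to one new vertex, all sinks to another, and the faces in each window of the block to a vertex of their own. Join the new vertices to a root. By the integrality theorem for flows, the value on each arc can be rounded up or down so that we again have a circulation.

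After rounding, at most $2m^{-2}\sum_{\rm tile}|\dv u|+2$ cubes have a source or a sink. Give each of them an extra entrance or exit through an unused face. Now every cube has as many entrances as exits, at most two of each, and they lie on different faces.

\emph{Pipes.} Put $\lambda_1=C_0\sqrt m$. Inside each $m$-cube we define a full pattern on the concentric cube of side $m-2\lambda_1$. Pair entrances with exits, pairing opposite faces whenever possible. For each pair, partition the cube into directed paths from the entrance to the exit, either straight or L-shaped and nested, and extend them by one step at both ends. Join every black site to its successor. This is a perfect matching, which we call a \emph{pipe}. It has flux $1/2$ per unit area through these two faces and none through the others.

Two pipes in one cube use disjoint sets of directions, and neither set contains two opposite directions. The convex hulls of the two sets are therefore disjoint. In an alternating cycle, the mean black-to-white direction would be the same for both matchings. Hence the union of two pipes is an acyclic full pattern. If there is only one pipe, add the matching of the cube by dimers parallel to an axis that the pipe does not use. The union is acyclic for the same reason. If there is no pipe, use parallel straight lines.

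\emph{Seams.} Connect facing cubes by seams with cross-section $\sqrt m\times\sqrt m$. Use the same seams, with equal data at both ends, to reach the surface of the block. Only the extra entrances and exits cause a mismatch. Connect each block to the adjacent blocks, or to $\xi$, by seams with cross-section $k\times k$. Leave the rest of $T$ empty.

Apart from the extra entrances and exits, and from the windows within distance $2N\lambda$ of an edge of the tile, the flux through a window of the block is that of $u$ through the window of the tile opposite to it, up to $Ck^2/N$. Let $S$ consist of the sets from Lemma \ref{lem:seam} and the sites within distance $2$ of the surface of the empty part. It is connected. Its size per tile is at most
\[
C\bigl((h/m)^3m^{3/2}+h^2/k+h\lambda\bigr)\le Ch^2/N .
\]
Every strand in a cube reaches a seam, so everything is tied. Counting six edges for each vacancy in a seam gives the bound.
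\end{proof}

\section{Entropy bounds}\label{sec:entropy}

\begin{lemma}\label{lem:pressure}
Both $\log Z(\Lambda_L)$ and $\log\Xi_L$ differ from $pL^3$ by at most $C(1+J+|\mu|)L^2$.
\end{lemma}

\begin{proof}
Glue $a^3$ acyclic patterns on adjacent translates of $\Lambda_L$. Apply Lemma \ref{lem:repair}, with $S$ the union of their boundary layers. This gives
\[
Z(\Lambda_L)^{a^3}\le\exp\bigl(C(1+J+|\mu|)a^3L^2\bigr)\,\Xi_{aL+C}.
\]
Conversely, translate a polygon until it sticks out of $\Lambda_L$ by one layer. Its restriction is acyclic, so $\Xi_L\le\exp(C(1+J+|\mu|)L^2)Z(\Lambda_L)$. Now take $a=1$ and $a\to\infty$, and recall that $Z(\Lambda_L)\ge e^{pL^3}$.
\end{proof}

Given $\theta<1$, a full pattern on the $K$-cube at $z$ is \emph{polarized} if $|\jb(z)|_1>\theta$. For a full pattern on a set $V$, let $\Pol$ be the number of polarized $K$-cubes in $V$.

\begin{lemma}\label{lem:pol}
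We have $\kappa>0$. There are $\theta<1$ and $\eps_K\to0$ such that the following holds for large even $K$.
\begin{enumerate}
\item For finite $V$, the sum over the full patterns on $V$ with no cycle inside a $K$-cube satisfies
\[
\sum e^{\mu|V|+\kappa\Pol/4}\le\exp\bigl((p+\eps_K)|V|+C_K|\partial V|\bigr).
\]
\item Let $\mu\ge-2$, and let $P$ be an equilibrium measure with $1-\rho(P)$ small in terms of $K$. Then $P(|\jb_\eta(0)|_1>\theta)\le1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $3\times3$ square has two Hamiltonian paths between opposite corners. Stacking such squares gives $\kappa\ge(\log2)/9$.

For $\sigma\in\{\pm1\}^3$, a \emph{$\sigma$-edge} leads from a black site in one of the directions $\sigma_ie_i$. Each site lies on three of them. On a cube of odd side $a$, complementation matches the full patterns made of $\sigma$-edges with the dimer coverings by $\sigma$-edges, where dimers may stick out. By symmetry their number $\mathcal D_a$ does not depend on $\sigma$. The union of a $\sigma$-covering and a $(-\sigma)$-covering is acyclic, since $\sigma\cdot x$ is monotone along its paths. Hence $\mathcal D_a^2\le\mathcal N_a$. Fix $a$ such that $\mathcal D_a\le e^{0.6\kappa a^3}$.

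A full pattern on a $K$-cube has at most $K^3+CK^2$ edges. If it is polarized, then for some $\sigma$ all but $(1-\theta)K^3+CK^2$ of them are $\sigma$-edges. Divide the cube into cubes of side $a$. The fraction of these that contain another edge is small if $\theta$ is close to $1$ and $K$ is large. So there are at most $e^{3\kappa K^3/4}$ polarized patterns.

For (1), apply H\"older's inequality over the $K^3$ grids of $K$-cubes. In each grid, a cube contained in $V$ contributes at most $e^{\mu K^3}(\mathcal N_K+e^{\kappa K^3})$. At most $K^3|\partial V|$ sites of $V$ are left over. Finally use $\kappa+\mu\le p$.

For (2), put $\delta=1-\rho(P)$, and let $\pi$ be the probability that a given $K$-cube is full and polarized. By \eqref{eq:var}, $s(P)\ge\kappa-2\delta$. Bounding the entropy of the cube, we get
\[
(\kappa-2\delta)K^3\le\log3+\tfrac34\pi\kappa K^3+(1-\pi)\log\mathcal N_K+\delta K^6\log16 .
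\]
Thus $\pi+\delta K^3\le1/2$.
\end{proof}

\section{Filling holes}\label{sec:peierls}

We choose the parameters in the following order. First comes a small absolute constant $\eps$ with $1/\eps$ an integer. Put $N=\eps^{-3}$ and $M=2^{1/\eps^2}\eps^{-5}$. Then $m$ in \eqref{eq:scales} is taken large, then $\delta$ small, and finally $J$ large. Constants $c,C$ do not depend on any of these, while $C_m$ may depend on $\eps$ and $m$. Terms $O(L^2)$ may depend on all of them.

Put $\ell=M\lceil J\rceil$ and $\mu_1=(\log16)/\delta$. In this section we assume
\begin{equation}\label{eq:hyp}
\mu_c\le\mu\le\mu_1,\qquad p'(\mu+)\ge1-\delta .
\end{equation}
We let $\eta$ be a sample of a permutation-invariant equilibrium measure with density at least $1-\delta$.

\subsection{Contours}
Let $\omega$ be a polygon in $\Lambda_L$ and $U=\Z^3\setminus V$. We assume that $\diam\omega>10\ell$. The other polygons have total weight $O(L^3)$ and affect none of the bounds.

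Fix a grid of \emph{cells} of side $\ell$. The \emph{surroundings} of a cell are the $27$ cells within one $*$-step of it. A cell is \emph{liquid} if fewer than $\eps\ell^3$ sites of its surroundings are vacant, \emph{void} if fewer than $\eps\ell^3$ are occupied, and \emph{mixed} otherwise. A liquid cell never touches a void one. A void cell is \emph{deep} if there is no mixed cell within two steps.

A \emph{hole} is a $*$-component of the union of the surroundings of the non-liquid cells. Exactly one hole is infinite. The non-deep cells of a hole, and the cells that touch it from outside, are within two steps of one of its mixed cells. A cell of a hole is \emph{active} unless it is deep and contains no monomer. A \emph{contour} is a hole together with the lists of its mixed, deep and active cells. Its \emph{size} is the number of active cells.

The active cells of a hole are connected by steps of bounded length. To see this, follow the polygon, and use (T) to replace each excursion out of the hole by a path along the boundary of the hole. Hence at most $C^a$ contours of size $a$ contain a given active cell.

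Fix a family of contours that includes the infinite one. Let $W$ be the union of its holes and $D$ the union of their deep cells. Let $\nu$ be the number of mixed cells and $\nu'$ the number of active deep cells in the family. Put $\alpha=\nu\ell^2$. Let $b'$ be the number of edges of $\partial V$ that touch $D$, and $b$ the number of other edges of $\partial V$ in $W^{\ell/4}$. Then
\begin{equation}\label{eq:deep}
|W^{\ell}\setminus D|\le C\ell\alpha,\qquad|V\cap D|\le C\ell b',\qquad\ell\nu'\le C(b'+\ell\nu).
\end{equation}
The second bound follows from (I). For the third, note that the polygon crosses $\ell$ parallel planes in the surroundings of an active deep cell, and that most of these planes also contain a vacancy there.

\begin{prop}\label{prop:peierls}
Assume \eqref{eq:hyp} and let $0\le t\le\min(p,1/\ell)$. The sum over the polygons in $\Lambda_L$ that have the given contours, and possibly others, satisfies
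\[
\sum_\omega w(\omega)\exp\Bigl(J\bigl(c\eps^{2/3}\alpha+(1-2\eps)b'+\text{\rm total size}\bigr)+t|W\cap\Lambda_L|\Bigr)\le e^{pL^3+O(L^2)}.
\]
\end{prop}

\subsection{Plans and their cost}
A \emph{plan} consists of a grid of tiles, a partition of the tiles into \emph{kept}, \emph{designed} and \emph{filled} ones, and a marked monomer in the surroundings of the first mixed cell of each hole. Let $R$ be the union of the designed and filled tiles. We shall always have $D\subset R\subset W^{\ell/3}$. Put $\Lambda'=\Lambda_L^{10\ell}$.

A plan \emph{costs at most $X$} for $\omega$ if for almost every $\eta$ there is a polygon $\omega'$ with the following two properties. First, outside a set of $C_m(\alpha+\ell\nu')+O(L^2)$ sites that depends only on the plan and the contours, $\omega'$ agrees with $\omega$ on the kept tiles, agrees with $\eta$ on the filled part of $\Lambda'$, and is empty elsewhere. Second,
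\[
\E|\partial V(\omega')|\le\En(\omega_{\rm kept})+\E\,\En(\eta_{{\rm filled}\cap\Lambda'})+X+C\delta\ell\nu'+O(L^2).
\]

A set $F$ with $D^{\ell/20}\subset F\subset W^{0.3\ell}$ defines a partition of any grid of tiles, as follows. Let $\varphi=\overline{\mathbf 1_F}$, and let $\varphi'(z)$ be the average of $\varphi$ over the cube of side $10h$ centered at $z$. Tiles within distance $20h$ of $\{\eps^3\le\varphi'\le1-\eps^3\}$ are designed. Any other tile is kept if $\varphi'<\eps^3$ on it, and filled if $\varphi'>1-\eps^3$ on it. By (I),
\begin{equation}\label{eq:count}
\#\{\text{designed tiles}\}\le C|\partial F|/(\eps h)^2 .
\end{equation}
Call the $*$-components of the designed tiles \emph{collars}. Kept and filled tiles never touch. So by (T), the tiles that touch a collar from one component of its complement all have the same type. Finally, each collar of diameter less than $\ell^{3/4}$ is given the type of the tiles around it, and so is everything it encloses.

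\begin{lemma}\label{lem:cost}
Suppose that $D^{\ell/20}\subset F\subset W^{\ell/5}$ and $b+|\partial F|\le C\alpha$. Let $u$ be an admissible field, depending on $\eta$, with
\[
|u-\jb_\omega|\le C(\varphi+1/K),\qquad|u-\jb_\eta|\le C(1-\varphi+1/K).
\]
Then there is a grid for which at most $C\eps\alpha$ edges of $\partial F$ lie within distance $K$ of a tile face, and for which the plan costs at most
\[
3\sum_{\rm designed}\E|\dv u|+\frac Ch\bigl|U\cap F^{Ch}\setminus F\bigr|+C\eps\alpha .
\]
\end{lemma}

\begin{proof}
Put $\omega$ on the kept tiles and $\eta$ on the filled part of $\Lambda'$. Apply Lemma \ref{lem:flow} to each collar. By \eqref{eq:count} the terms $Ch^2/N$ add up to at most $C\eps\alpha$.

Consider a face between a designed and a kept tile. Translate one of its windows by at most $K$. By the divergence theorem, the flux of $j_\omega$ changes by $O(kK)$ plus twice the color imbalance of $U$ in the slab that is swept out. Tiling the slab with dominoes bounds this imbalance by the number of edges of $\partial V$ in the slab. So the face contributes to the bound of Lemma \ref{lem:flow} at most $C$ times
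\[
h^2/N+\#\{\text{edges of $\partial V$ within distance }K\}+\sum(\varphi+\mathbf 1_F+\mathbf 1_{U\setminus F}),
\]
where the sum is over the sites adjacent to the face.

Average over the $h^3$ grids. The second terms add up to at most $CbK/h$. The terms $\mathbf 1_{U\setminus F}$ give the middle term of the claim. For $\varphi+\mathbf 1_F$, fix an auxiliary grid of $h$-cubes. At most $C\alpha/(\eps h)^2$ of them can meet such a face, and in each of these the sum of $\varphi+\mathbf 1_F$ is at most $C\eps^3h^3$. A site is adjacent to a face for a fraction $C/h$ of the grids. The average contribution is therefore at most $C\eps\alpha$.

Faces of filled tiles are treated in the same way, with $1-\varphi$ in place of $\varphi$. Here the vacancies of $\eta$ add at most $C\delta Kh^2$ per face in expectation. By Markov's inequality, one grid satisfies all these bounds and the one on $\partial F$.

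It remains to make one polygon. Let $S$ contain the sets from Lemma \ref{lem:flow}, the boundary layer of $\Lambda'$, and a path from this layer to an active cell of the infinite hole. Each component of $S$ has an even number of sites of degree one, because $\omega$ and $\eta$ cross every finite edge cut an even number of times.

In the cells within two steps of a mixed cell, add to $S$ a connected grid of lines with spacing $\ell^{2/3}$. Connect the marked monomers and the collars to it. There are at most $C_m\alpha\ell^{-3/4}$ collars, so all this takes at most $\eps\alpha$ sites. Within each hole, join the active cells by further lines of total length $C\ell(\nu+\nu')$. If these lines were added to $S$ too, the configuration would be tied. Indeed, every strand of $\eta$ ends at a collar or at the boundary of $\Lambda'$, and the kept arcs of $\omega$ connect the different holes.

We add only the parts of these lines outside $D$, and their sites in $D$ that are vacant in $\eta$, together with the neighbors of those sites. At most $C\nu+2$ components remain. Adding that many pairs of consecutive sites on the lines ties the configuration. The expected number of added sites is at most $C\eps\alpha+C\delta\ell\nu'+O(L^2)$. Now apply Lemma \ref{lem:repair}.
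\end{proof}

\subsection{Choice of the plan}
Let $E$ be the number of edges of $\partial V$ that touch $R$, and let $\Pol$ refer to the restriction of $\omega$ to $V\cap R$.

\begin{lemma}\label{lem:choice}
Every $\omega$ with the given contours has a plan of cost at most $X$, where
\[
(1-\eps)(E-b')+\frac{\kappa}{4J}\Pol-X\ge c\eps^{2/3}\alpha .
\]
\end{lemma}

\begin{proof}
\emph{Large energy.} Take $F=W^{0.3\ell}$ and $u=0$. The boundary of $F$ is made of flat pieces, so there are at most $C\alpha/h^2$ designed tiles. The construction above then costs at most $C\alpha$, while $E-b'\ge b$. This proves the lemma unless $b\le C\alpha$, which we now assume.

In the remaining plans $E-b'\le b$. So it suffices to find one whose \emph{gain} $E-b'+\kappa\Pol/(4J)-X$ is at least $c\eps^{2/3}\alpha$.

\emph{The set to be filled.} On average over $0\le a\le\ell/4$, the layer $W^{a+1}\setminus W^a$ contains at most $C\eps\alpha$ vacancies and touches at most $C\alpha/\ell$ edges of $\partial V$. Likewise, $D^{a+1}\setminus D^a$ contains on average at most $C\eps\alpha$ monomers. By the Hardy--Littlewood maximal inequality there is $a\in[\ell/10,\ell/6]$ such that these bounds hold, with a larger $C$, for the averages over all intervals that contain $a$. Put
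\[
F_0=(U\cap W^a)\cup D^a .
\]
All but $C\eps\alpha$ edges of $\partial F_0$ belong to $\partial V$, none touches $D$, and $|\partial F_0|\le C\alpha$. In the surroundings of the mixed cells, $F_0$ coincides with $U$.

Shifting $\eta$ by $e_1$ changes $\jb_\eta$ to $-\jb_\eta+O(1/K)$. We use this symmetry through the identity
\begin{equation}\label{eq:sym}
\tfrac12|x+y|+\tfrac12|x-y|=\max(|x|,|y|).
\end{equation}
Put $\theta'=(2+\theta)/3<1$. By Lemma \ref{lem:pol}(2),
\begin{equation}\label{eq:theta}
\E\max(\theta,|\jb_\eta|_1)\le\theta',\qquad\E|\jb_{\eta,i}|\le\theta'/3 .
\end{equation}

\emph{The near cut.} Take $F=F_0$. Let $\tilde\omega$ be $\omega$ without the edges that touch $F_0$, and set
\[
u_i(z)=\jb_{\tilde\omega,i}(z)+\varphi(z+e_i)\,\jb_{\eta,i}(z).
\]
Since $\tilde\omega$ lives on the complement of $F_0$, both $2|\jb_{\tilde\omega}|_\infty$ and $|\jb_{\tilde\omega}|_1$ are at most $1-\varphi+C/K$. So $u$ is as required in Lemma \ref{lem:cost}. With $q=\overline{\chi\mathbf 1_{F_0}}$,
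\[
\dv u=-2q+\jb_\eta\cdot\nabla\varphi+\varphi\,\dv\jb_\eta+\overline{\chi\mathbf 1_{F_0^c}(\deg_{\tilde\omega}-2)} .
\]
Summed over the designed tiles, the last two terms have expected absolute value at most $C\eps\alpha$. For the first, $\E|\dv\jb_\eta|\le2\delta$. For the second, count the edges of $\omega$ in $\partial F_0$, and bound the color imbalance of $U\setminus F_0$ by its boundary edges within distance $Ch$ of $F_0$. Both numbers are small by the choice of $a$.

Define
\[
\Delta=\sum_i\bigl(|\nabla_i\varphi|-2|q|\bigr)_+,\qquad g=6|q|+\Delta=\sum_i\max\bigl(2|q|,|\nabla_i\varphi|\bigr).
\]
Both $|\nabla_i\varphi(z)|$ and $|q(z)+q(z+e_i)|$ are at most the density, in the $K$-cube at $z$, of the edges of $\partial F_0$ parallel to $e_i$. Tiling two opposite faces of that cube with dominoes shows that $\sum_z|\nabla_iq|\le C|\partial F_0|/K$. Hence, for every set $A$,
\begin{equation}\label{eq:g}
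\sum_Ag\le\#\{\text{edges of $\partial F_0$ in }A^K\}+C\eps\alpha .
\end{equation}
Moreover, $|\jb_\eta\cdot\nabla\varphi|\le2|q||\jb_\eta|_1+\sum_i|\jb_{\eta,i}|(|\nabla_i\varphi|-2|q|)_+$. So \eqref{eq:sym} and \eqref{eq:theta} give
\[
3\,\E\bigl|-2q+\jb_\eta\cdot\nabla\varphi\bigr|\le6|q|+\theta'\Delta+Cg/K=g-(1-\theta')\Delta+Cg/K .
\]
Let $T$ be the union of the designed tiles for the grid from Lemma \ref{lem:cost}, and put $\Delta_T=\sum_T\Delta$. By \eqref{eq:g}, $\sum_Tg\le E-b'+C\eps\alpha$. The middle term in Lemma \ref{lem:cost} is at most $C\eps\alpha$ by the choice of $a$. Therefore
\begin{equation}\label{eq:near}
\text{gain of the near cut}\ \ge\ (1-\theta')\Delta_T-C\eps\alpha .
\end{equation}

\emph{Regularization.} Let $\Per(G)$ be the number of sites outside $G$ that have a neighbor in $G$. This set function is submodular. In the spirit of \cite{atw}, let $G_0$ be a maximal minimizer of
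\[
\Per(G)+|F_0\setminus G|/r,\qquad G\subset F_0 .
\]
The minimum lies in $[0,C\alpha]$. It drops by at least $|F_0\setminus G_0|/(2r)$ when $r$ is doubled. So we can choose $r=2^i\lceil J\rceil\eps^{-3}$ with $0\le i\le\eps^{-2}$ such that
\begin{equation}\label{eq:close}
|F_0\setminus G_0|\le C\eps^2r\alpha .
\end{equation}
Note that $r\le\eps^2\ell$.

Call $G$ \emph{stable} if $\Per(G)\le\Per(G')+|G\setminus G'|/r$ for all $G'\subset G$. The set $G_0$ is stable. For stable $G$ and any $A$, submodularity gives $\Per(A\cup G)\le\Per(A)+|G\setminus A|/r$. So finite unions of stable sets are stable, and $G_0$ contains every finite stable subset of $F_0$. A cube of side $7r$ has a non-empty stable subset, namely a minimizer of $\Per(A)-|A|/r$. Hence $G_0\supset D^{\ell/20}$.

Let $G_s$ be the set of sites within $\ell^1$-distance $s$ of $G_0$. It is a union of translates of $G_0$, so it is stable, and $|G_{s+1}\setminus G_s|=\Per(G_s)$. Comparison with $G_0$ gives $\Per(G_s)\le(1+1/r)^s\Per(G_0)$. Thus
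\begin{equation}\label{eq:per}
c\eps^{2/3}\alpha\le\Per(G_s)\le C\alpha\qquad(s\le r).
\end{equation}
For the lower bound, note that $G_s$ differs from $F_0$ in at most $C\eps^2\nu\ell^3$ sites, and apply (I) in the surroundings of the mixed cells.

Let $\langle\cdot\rangle$ denote the average over $\eps r\le s<2\eps r$. Let $Y_s$ be the number of edges of $\partial V$ in $G_s$ that do not touch $D$. It increases with $s$ and is at most $C\alpha$. Shifting $s$ by $Ch$ therefore changes $\langle Y_s\rangle$ by less than $\eps\alpha$. We claim that
\begin{equation}\label{eq:key}
3\langle\Per(G_s)\rangle\le\langle Y_s\rangle+2\Delta_T+C\eps\alpha .
\end{equation}

For $\tau\in(\eps^3,1-\eps^3)$, let $H_\tau$ consist of the filled tiles of the near cut and the sites of $T$ where $\varphi'>\tau$. The set $\{\varphi'>\tau\}$ differs from $F_0$ in at most $C_m\alpha$ sites, and the small collars enclose at most $C_m\ell^{3/4}\alpha$ sites. So $H_\tau$ differs from $F_0$ in at most $\eps^2r\alpha$ sites. Stability with $G'=G_s\cap H_\tau$ gives
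\[
\Per(G_s)\le\#\{z\in G_{s+1}\setminus H_\tau\text{ adjacent to }H_\tau\}+|H_\tau\cap G_{s+1}\setminus G_s|+|G_s\setminus H_\tau|/r .
\]
By \eqref{eq:close} and \eqref{eq:per}, the last two terms have average at most $C\eps\alpha$. A site $z$ counted in the first term lies in $T$, together with its $6h$-neighborhood. It is counted for a set of $\tau$ of length at most $\max_{y\sim z}|\varphi'(y)-\varphi'(z)|$. Integrated over $\tau$, the first term is thus at most $1+C/h$ times the sum of $|\nabla\varphi|_\infty$ over $T\cap G_{s+Ch}$. Finally,
\[
3|\nabla\varphi|_\infty\le6|q|+3\Delta=g+2\Delta .
\]
So \eqref{eq:key} follows from \eqref{eq:g}.

\emph{The far cut.} Now take $F=G_s$, let $\varphi$ refer to this set, and put
\[
u_i(z)=\jb_{\omega,i}(z)+\varphi(z+e_i)\bigl(\jb_{\eta,i}(z)-\jb_{\omega,i}(z)\bigr).
\]
Then
\[
\dv u=(\jb_\eta-\jb_\omega)\cdot\nabla\varphi+(1-\varphi)\dv\jb_\omega+\varphi\dv\jb_\eta .
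\]
The designed tiles lie in $G_{s+Ch}\setminus G_{s-Ch}$. The set $G_{s-Ch}$ is filled, because its components are too large to lie inside a small collar. So $E-b'\ge Y_{s-Ch}$.

The last two terms of $\dv u$ contribute at most $C(Y_{s+Ch}-Y_{s-Ch})+\eps\alpha$ to the cost. The middle term in Lemma \ref{lem:cost} has average at most $C|U\cap G_{3\eps r}\setminus G_0|/(\eps r)$. This is at most $C\eps\alpha$, by \eqref{eq:close} and the choice of $a$.

Next, $K^3|\nabla\varphi(z)|_\infty$ is at most the number of sites of $G_{s+1}\setminus G_s$ in $z+[0,K]^3$. By \eqref{eq:sym} and \eqref{eq:theta}, the sites with $|\jb_\omega(z)|_1\le\theta$ contribute at most $3\theta'\Per(G_s)+C\eps\alpha$ through the first term of $\dv u$. Every other site contributes on average at most $C/(\eps r)$, and only if it is within distance $K$ of $G_{2\eps r}\setminus G_{\eps r}$.

At most $C_m\alpha$ of these other sites have a $K$-cube that is not full. At most $C\eps^2r\alpha$ have a $K$-cube that is not contained in $G_{(2-\eps)\eps r}$. These two classes contribute at most $C\eps\alpha$. Each remaining site is counted in $\Pol$ for a fraction at least $\eps/2$ of the values of $s$. This pays for it, since $r\ge J\eps^{-3}$ implies $C/(\eps r)\le\kappa\eps/(8J)$.

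Using \eqref{eq:key} and \eqref{eq:per}, we obtain
\begin{align*}
\langle\text{gain of the far cut}\rangle&\ge\langle Y_s\rangle-3\theta'\langle\Per(G_s)\rangle-C\eps\alpha\\
&\ge c\eps^{2/3}\alpha-2\Delta_T-C\eps\alpha .
\end{align*}
For small $\eps$, either this bound or \eqref{eq:near} is at least $c\eps^{2/3}\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:peierls}]
Assign to each $\omega$ the plan from Lemma \ref{lem:choice}. Since $m$ is large in terms of $M$, the number of plans is at most
\[
h^3\,3^{C\ell\alpha/h^3}(27\ell^3)^\nu\le h^3e^{\eps J\alpha}.
\]
Fix a plan and the pattern $\xi$ on its kept tiles. Let $X$ be the smallest of the costs that belong to polygons with these data. Each of these polygons satisfies
\[
w(\omega)\le w(\xi)\,e^{-J(X+c\eps^{2/3}\alpha+(1-\eps)b')}\,e^{\mu|V\cap R|+\kappa\Pol/4-\eps JE}.
\]
For given $V\cap R$, sum by Lemma \ref{lem:pol}(1). By \eqref{eq:deep},
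\[
|V\cap R|\le C\ell(\alpha+b'),\qquad|W\cap\Lambda_L|\le|R\cap\Lambda_L\setminus V|+C\ell(\alpha+b').
\]
Also $|\partial(V\cap R)|\le E+C_m\alpha$, and we may assume that $\eps_K\ell\le\eps^2J$. The set $V\cap R$ is determined by its $E$ boundary edges, which lie in or next to active cells. So the sum of $e^{-\eps JE/2}$ over these sets is at most $\exp(C\ell^3(\nu+\nu')e^{-\eps J/2})$. The total size is at most $C(\nu+\nu')$. Using \eqref{eq:deep} once more, the polygons with our data contribute to the sum in the proposition at most
\begin{equation}\label{eq:upper}
w(\xi)\exp\bigl(p|R\cap\Lambda_L|-JX-cJ(\eps^{2/3}\alpha+\eps\ell\nu')\bigr).
\end{equation}

Now carry out the plan for a polygon with cost $X$. For each value of $\eta$ on the filled part of $\Lambda'$, select an outcome $\omega'$ of largest weight. By Jensen's inequality and \eqref{eq:anyshape}, the sum of these weights is at least
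\begin{equation}\label{eq:lower}
w(\xi)\exp\bigl(p|R\cap\Lambda_L|-JX-(C\delta J+C_m\mu_1)(\alpha+\ell\nu')-O(L^2)\bigr).
\end{equation}
Given the plan, a polygon $\omega'$ arises from at most $\exp(C_m(\alpha+\ell\nu')+O(L^2))$ choices of $\xi$ and of this value of $\eta$. Compare \eqref{eq:upper} with \eqref{eq:lower}, and sum over $\xi$ and over the plans. The result is at most $e^{O(L^2)}\Xi_{L+C\ell}$, and Lemma \ref{lem:pressure} completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:gc} and \ref{thm:can}}\label{sec:proofs}

\subsection{Grand-canonical ensemble}

\begin{proof}[Proof of Theorem \ref{thm:gc}]
We may take $\delta$ as small as Section \ref{sec:peierls} requires. By \eqref{eq:var}, every equilibrium measure satisfies $\mu\le p\le\log16+\mu\rho$. So \eqref{eq:hyp} holds at $\mu_1$. Let $\mu$ be the smallest value at which it holds, which exists by right-continuity. Suppose that $\mu>\mu_c$, so that $p=p(\mu)>0$. For small $t>0$ we estimate
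\[
\Xi_L(\mu-t)\,e^{tL^3}=\sum_\omega w(\omega)e^{t|U\cap\Lambda_L|}.
\]
By (I), at most $C\ell|\partial V|$ vacancies lie outside the holes. If there are more than $\delta L^3/4$ of them, then $J|\partial V|\ge c\delta L^3/M$. Apply Lemma \ref{lem:pol}(1), with a value of $K$ that is large in terms of $\delta/M$, and sum over $\partial V$. For large $J$, these polygons have total weight at most $\exp((p-c\delta/M)L^3)$. For small $t$ they contribute at most $e^{pL^3}$.

For the other polygons, write $e^{t|W_i|}\le1+t|W_i|e^{t|W_i|}$ for each finite hole $W_i$. Expand the product, and apply Proposition \ref{prop:peierls} to each term. A finite hole of size $a$ has at most $(C\ell a)^3$ sites. So these polygons contribute at most
\[
\exp\Bigl(pL^3+O(L^2)+t\delta L^3/4+CtL^3\sum_{a\ge1}(C\ell a)^3C^ae^{-Ja}\Bigr).
\]
For large $J$ we conclude that $p(\mu-t)\le p(\mu)-t(1-\delta/2)$. Hence $p'(\mu-)\ge1-\delta/2$, and \eqref{eq:hyp} holds slightly to the left of $\mu$. This contradiction shows that $\mu=\mu_c$.
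\end{proof}

\subsection{Walks of fixed length}
From now on $\mu=\mu_c$. Then $p=0$, and \eqref{eq:hyp} holds. We measure the surface of a walk by
\[
\Pi(\omega)=\diam V+\min_{A\text{ finite}}\bigl(|\partial A|+|V\setminus A|/\ell\bigr).
\]

\begin{lemma}\label{lem:droplet}
For large $J$, the sum of $w(\omega)e^{cJ\Pi(\omega)}$ over all walks from the origin is finite.
\end{lemma}

\begin{proof}
Consider the walks with a given endpoint, a given diameter $d$ and a given value $\pi=\lfloor\Pi\rfloor$. Let $w_*$ be their total weight. Let $d'$ be a multiple of $\ell$ between $d+100\ell$ and $d+101\ell$. Place $a^3$ such walks at the points of a cubic array with spacing $2d'$, and call their union $\omega$.

Let $S$ consist of the axis-parallel lines, across the whole array, through the corners of the boxes spanned by the two endpoints of each walk. This set is connected and has at most $Ca^3d'$ sites. Lemma \ref{lem:repair} turns $\omega$ into a polygon $\omega'$, and each $\omega'$ has at most $e^{Ca^3d'}$ preimages. Let $D$, $\nu$ and $\alpha$ refer to the infinite contour of $\omega'$. The cells at distance more than $10\ell$ from all the walks belong to $D$. Let $b'(\omega)$ and $b'(\omega')$ count the boundary edges of $\omega$ and of $\omega'$ that touch $D$.

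Within one period of the array, a layer of cells that is not contained in $D$ contains a cell outside $D$ that touches $D$. In total there are at most $C\nu$ such cells. This has two consequences.

First, at most $C\ell\nu$ sites of $S$ are within distance $C$ of the complement of $D$. Hence
\[
w(\omega)\le w(\omega')\exp\bigl(J(b'(\omega')-b'(\omega))+CJ\ell\nu+Ca^3d'\bigr),
\]
and also $b'(\omega')\le b'(\omega)+Ca^3d'$.

Second, $a^3\pi\le C(\alpha+b'(\omega))$. Indeed, a lattice plane that meets a walk contains a boundary edge of that walk, and this edge either touches $D$ or lies in one of the layers above. This bounds the diameters. For the second term of $\Pi$, take for $A$ the complement of $D$ within one period, and use (I) in the deep cells.

Sum Proposition \ref{prop:peierls}, with $t=0$, over the infinite contours. Together with the preceding bounds this gives
\[
w_*^{a^3}\exp(c\eps^{2/3}Ja^3\pi)\le\exp\bigl(C\eps Ja^3d'+O(a^2d'^2)\bigr).
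\]
Let $a\to\infty$. Since $d\le\pi$ and $\eps$ is a small absolute constant, we get $w_*\le e^{CJ\ell-cJ\pi}$. There are at most $C(\pi+1)^4$ classes for each $\pi$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of (1) in Theorem \ref{thm:can}]
By \eqref{eq:Zw} we have to estimate the total weight of the walks with $n$ monomers. If $n\ge\ell^3$, then $\Pi\ge cn^{2/3}$, since either $|A|\ge n/2$ or $|V\setminus A|\ge n/2$. So Lemma \ref{lem:droplet} gives the upper bound.

For the lower bound, let $Z^+$ be the weight of the acyclic patterns on $\Lambda_L$ with at least $L^3/2$ monomers. The restriction of $\eta$ is such a pattern with probability $x\ge1/2$. By \eqref{eq:anyshape},
\[
0\le\log2+x\log Z^++(1-x)\log Z(\Lambda_L).
\]
Lemma \ref{lem:pressure} then gives $Z^+\ge e^{-CJL^2}$. Let $a_n$ be the weight of the polygons with $n$ monomers, up to translation. Closing the patterns with Lemma \ref{lem:repair}, we find for every $L\ge C$ an even $n(L)\in[L^3/3,2L^3]$ with $a_{n(L)}\ge e^{-CJL^2}$.

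The usual concatenation of polygons \cite[Theorem 3.2.3]{ms} places two polygons side by side and flips a switch. It does not increase the energy, so $a_{n+n'}\ge a_na_{n'}/2$. From a large even $n$ we can split off a number $n(L)$ between $n/20$ and $n/2$. Iterating, we get $a_n\ge e^{-CJn^{2/3}}$ for all even $n\ge4$. Deleting an edge or a monomer from a polygon gives the lower bound for walks.
\end{proof}

\begin{proof}[Proof of (2) in Theorem \ref{thm:can}]
By (1) and Lemma \ref{lem:droplet}, we have $\Pi\le Cn^{2/3}$ with probability at least $1-\exp(-\beta n^{2/3})$. On this event there is a set $A$ with $|\partial A|\le Cn^{2/3}$ and $|V\setminus A|\le C\ell n^{2/3}\le\gamma n/2$. By isoperimetry, $|A|\le Cn$.

Take a grid of cubes of side $r=\lfloor c\gamma n^{1/3}\rfloor$. By (I), the cubes that are less than half filled by $A$ contain at most $Cr|\partial A|\le\gamma n/2$ sites of $A$. The number of the other cubes is at most $2|A|/r^3\le C\gamma^{-3}$.
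\end{proof}

\appendix
\section{Weak attraction}\label{app:weak}

The argument below uses the idea of Hammond and Helmuth \cite{hh} that a weak attraction is outweighed by entropic repulsion.

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Put $v(\omega)=e^{\beta\con(\omega)-f|V|}$, and suppose that $\mathcal X=\sum_nZ_ne^{-nf}$ is finite. For a finite set $B$, let $\con(\omega,B)$ be the number of lattice edges between $V(\omega)$ and $B$. We claim that the walks that start at a given site and avoid $B$ satisfy
\begin{equation}\label{eq:rep}
\sum v(\omega)e^{\beta\con(\omega,B)}\le C\mathcal X .
\end{equation}
This is clear for $\beta\le0$. Let $0<\beta\le1$, so that $|f|\le C$. Choose a set $T(\omega)$ of at least $c\con(\omega,B)-C$ sites of $B$ that are adjacent to $\omega$, and at distance at least $10R_0$ from each other and from the endpoints of $\omega$. Join the endpoints by an imaginary edge.

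For any $T'\subset T(\omega)$, the local operation from the proof of Lemma \ref{lem:repair} makes the walk pass through the sites of $T'$. This changes $v$ by a factor of at most $C^{|T'|}$. The new walk meets $B$ at each site of $T'$, and only near these sites. So it determines $|T'|$, and it has at most $C^{|T'|}$ preimages $(\omega,T')$. It follows that
\[
\sum v(\omega)(1+1/C)^{|T(\omega)|}\le\mathcal X ,
\]
which gives \eqref{eq:rep} for small $\beta$.

Cut a walk into $i$ consecutive pieces. Sum over them in reverse order, using \eqref{eq:rep} with $B$ the union of the earlier pieces. We get
\[
\sum_n\binom{n-1}{i-1}Z_ne^{-nf}\le(C\mathcal X)^i .
\]
Hence $\sum_nZ_ne^{-nf}(1+t)^{n-1}<\infty$ for small $t>0$. This contradicts the definition of $f$.
\end{proof}

\end{document}
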